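\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\End}{\mathrm{End}}
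\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}
\title{Embedded totally geodesic submanifolds of high codimension in closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study totally geodesic $k$-submanifolds of a closed hyperbolic $n$-manifold for $k\geq 2$, including the range $k<n/2$ where general position predicts no self-intersections. We show that only finitely many with a given trace field are embedded, and that only finitely many are embedded altogether if $k\geq\sqrt{2n}$. Under the Generalized Riemann Hypothesis the second conclusion holds for every $k\geq2$. The one case left out is that of $3$-manifolds lying in a trialitarian $7$-manifold.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $M=\HH^n/\Gamma$ be a closed hyperbolic manifold, and call a $k$-plane $P\subset\HH^n$ \emph{closed} if its stabilizer $\Gamma_P$ acts cocompactly on it. Then $N=P/\Gamma_P$ is immersed in $M$. By a \emph{totally geodesic submanifold} we always mean such an immersion, or equivalently the orbit $\Gamma P$. It is \emph{embedded} when distinct planes of the orbit are disjoint. Its \emph{trace field} is generated by the traces of $\Gamma_P$ on the Lie algebra of $\Isom(P)$.

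An arithmetic manifold of simplest type contains infinitely many totally geodesic submanifolds of each dimension $0<k<n$. The question treated here is whether infinitely many can be embedded. For $k=1$ they can: in the $3$-manifolds of Chinburg and Reid \cite{CR} every closed geodesic is simple. For $k\geq2$ and $2k\geq n$ they cannot, because two sheets are forced to cross transversally (see \S\ref{middle}). When $2\leq k<n/2$, two generic $k$-planes are disjoint and this argument gives nothing. We know of no earlier result in this range, even for surfaces in a $5$-manifold.

We show that general position gives the wrong prediction. For $0\leq t<k$, let $\mu_t(N)$ be the largest number of planes in $\Gamma P$ that contain a common $t$-plane. Thus $N$ is embedded if and only if $\mu_0(N)=1$, and then every $\mu_t(N)$ equals $1$.

One family has to be set aside. Call $N$ \emph{exceptional} if it has dimension $3$ and lies in a $7$-dimensional totally geodesic submanifold (possibly $M$) that is arithmetic of trialitarian type. An arithmetic $M$ that is not itself trialitarian has no exceptional submanifolds \cite[\S1]{BBKS}.

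\begin{theorem}\label{main}
Let $M$ be a closed hyperbolic manifold of any dimension, let $k\geq2$, and let $K\subset\C$ be a number field. Among the non-exceptional totally geodesic $k$-submanifolds $N$ of $M$ with trace field contained in $K$, only finitely many are embedded. Indeed, for each $J$ only finitely many satisfy $\mu_{k-2}(N)\leq J$.
\end{theorem}

For example, suppose that $M$ is defined by a quadratic form over a totally real field $F$. The special cycles cut out by $F$-rational subspaces have trace field contained in $F$. So all but finitely many of those of dimension at least two meet themselves in codimension at most two, however large $n$ may be.

Submanifolds with larger trace fields also occur \cite{BBKS}. Our next two results place no condition on the field.

\begin{theorem}\label{main2}
Let $M$ be a closed hyperbolic $n$-manifold, and let $2\leq k<n$ satisfy
\begin{equation}\label{range}
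k\geq 2\left\lfloor\frac{n+1}{k+1}\right\rfloor ,
\end{equation}
as it does whenever $k\geq\sqrt{2n}$. Then $M$ contains only finitely many embedded totally geodesic $k$-submanifolds. Indeed, for each $J$ only finitely many totally geodesic $k$-submanifolds satisfy $\mu_0(N)\leq J$.
\end{theorem}

\begin{theorem}\label{main3}
Assume the Generalized Riemann Hypothesis (GRH) for Dedekind zeta functions. Then Theorem \ref{main} holds with no condition on the trace field. In particular, a closed hyperbolic manifold contains only finitely many non-exceptional embedded totally geodesic submanifolds of dimension at least two.
\end{theorem}

The self-intersections come from rotations $\epsilon$ in the commensurator of $\Gamma$. The fixed set of a plane rotation has codimension two, so a plane $P$ of dimension at least two can cross it transversally, and then $P$ meets $\epsilon P$. Usually $\epsilon P\notin\Gamma P$. However, under a congruence condition at the primes in the denominator of $\epsilon$, strong approximation provides a rational isometry $\eta$ preserving $P$ with $\epsilon\eta^{-1}\in\Gamma$. An embedded submanifold must therefore avoid an open set in a congruence cover. We arrange for the level of this cover to be polylogarithmic in the height of $P$. Avoidance then contradicts the effective equidistribution theorem of Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}.

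Two of these steps have precedents in the work of Jung and Reid on surfaces in Bianchi orbifolds. They record a folklore argument that sets a forbidden region against equidistribution \cite[\S2.1]{JR}. They also use strong approximation for the stabilizer of a plane to move a crossing element into a prescribed congruence subgroup \cite[\S7.2]{JR}. The choice of an auxiliary prime of polylogarithmic size is borrowed from \cite{Ed} and \cite{EMMV}.

\section{Context and consequences}
\label{context}

\subsection{The middle dimension}
\label{middle}
For surfaces in $3$-manifolds, finiteness is contained in work of Hass \cite{Ha}. For $2k\geq n$ it is a standard consequence of the theorem of Mozes and Shah \cite{MS}. Along a subsequence, the tangent planes of distinct totally geodesic $k$-submanifolds become dense in the Grassmann bundle of a larger totally geodesic submanifold. That submanifold has dimension at most $2k$, so two sheets cross. Equidistribution also gives finiteness theorems for Shimura curves on surfaces \cite{MT} and for totally geodesic divisors \cite{KM}, again in at least half the ambient dimension. For comparison, when $k=10$ transversality covers $n\leq20$, Theorem \ref{main2} covers $n\leq64$, and Theorems \ref{main} and \ref{main3} cover every $n$.

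\subsection{Finite covers}
By Long \cite{Lo} and Bergeron \cite{Be}, every totally geodesic submanifold $N$ lifts to an embedding in some finite cover of $M$. Lemma \ref{mult} shows that such a cover has degree at least $\mu_0(N)$. In the setting of each of our theorems, the least possible degree therefore tends to infinity as $N$ varies.

\subsection{Malnormal subgroups}
For $k\geq3$ the self-intersections are visible in the fundamental group.

\begin{corollary}
In the setting of Theorem \ref{main} or Theorem \ref{main3}, suppose that $k\geq3$. Then $\pi_1(N)$ is malnormal in $\pi_1(M)$ for only finitely many $N$.
\end{corollary}

\begin{proof}
With finitely many exceptions there is $\gamma\in\Gamma\setminus\Gamma_P$ such that $P\cap\gamma P$ contains a line. Only finitely many pairs of planes of $\Gamma P$ meet a compact fundamental domain. Hence $\Gamma_P\cap\gamma\Gamma_P\gamma^{-1}$ acts cocompactly on $P\cap\gamma P$, and so is infinite.
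\end{proof}

\subsection{Cases not covered}
We use GRH only to find small primes that split in a varying trace field, and we do not know how to remove it outside the range \eqref{range}. We prove nothing about exceptional submanifolds. Nor do we treat cusped manifolds, since \cite{ELMW} concerns compact quotients.

\section{Preparation}
\label{prep}

From now on $\Gamma$ may be any cocompact lattice in $\Isom(\HH^n)$, and closed planes have dimension at least two. We write $\mu_t(P,\Gamma)$ for the number defined in \S\ref{intro}.

\subsection{Changing the lattice}

\begin{lemma}\label{mult}
Let $P$ be a closed plane.
\begin{enumerate}
\item If $\Gamma'<\Gamma$ has finite index, then $\mu_t(P,\Gamma')\leq\mu_t(P,\Gamma)\leq[\Gamma:\Gamma']\,\mu_t(P,\Gamma')$.
\item If $Q\supset P$ is a closed plane, then $P$ is closed for the action of $\Gamma_Q$ on $Q$, and $\mu_t(P,\Gamma_Q)\leq\mu_t(P,\Gamma)$.
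\end{enumerate}
\end{lemma}

\begin{proof}
The orbit $\Gamma P$ is a union of $[\Gamma:\Gamma']$ isometric copies of $\Gamma'P$, which gives (1). The orbit $\Gamma Q$ is locally finite, so only finitely many of its members contain $P$. They are permuted by $\Gamma_P$, and hence $\Gamma_P\cap\Gamma_Q$ has finite index in $\Gamma_P$. This gives (2).
\end{proof}

\subsection{Classical arithmetic lattices}
\label{classical}
Let $F\subset\R$ be a totally real number field. Let $A$ be a matrix algebra over $F$, or over a quaternion algebra with center $F$, and let $*$ be an involution of orthogonal type on $A$. Suppose that
\[
A\otimes_\Q\R=\prod_{\tau:F\to\R}\End(V_\tau),
\]
where $*$ is the adjoint for a quadratic form on each $V_\tau$, the space $V=V_{\mathrm{id}}$ is $\R^{n,1}$, and the other $V_\tau$ are positive definite. Choose a $*$-stable order $\cO\subset A$. The regular representation in a $\Z$-basis of $\cO$ embeds $A$ in some $M_m(\Q)$, with $\cO=A\cap M_m(\Z)$.

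Let $\bG\subset\SL_m$ be the identity component of the $\Q$-group $\{g\in A:g^*g=1\}$. Its Lie algebra is $\fg=\{\xi\in A:\xi^*=-\xi\}$. The group $\bG(\R)=\prod_\tau\SO(V_\tau)$ acts on the space $\HH^n$ of negative lines in $V$. We call a lattice \emph{classical} if, up to conjugacy, it is commensurable with the image of such a group $\bG(\Z)$. These are the arithmetic lattices of types I and II. Every other arithmetic lattice either has $n=3$, or has $n=7$ and is trialitarian \cite[\S2]{BBKS}.

Until \S\ref{general} we fix these data, take $\Gamma=\bG(\Z)$, and assume that $\Gamma$ is cocompact. Then $\bG$ and its semisimple $\Q$-subgroups are $\Q$-anisotropic. We also fix an even integer $q_0$ such that each prime $\ell\nmid q_0$ is unramified in $F$ and satisfies
\begin{equation}\label{local}
\cO\otimes\Z_\ell=\prod_{\mathfrak l\mid\ell}\End(\Lambda_{\mathfrak l}).
\end{equation}
Here $\Lambda_{\mathfrak l}$ is a unimodular quadratic lattice over the integers of $F_{\mathfrak l}$, and $*$ is the adjoint.

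We write $\A=\R\times\A_f$ for the adeles of $\Q$, and $\cK(b)$ for the principal congruence subgroup of level $b$ in $\SL_m(\widehat\Z)$. Thus $\Gamma=\bG(\Q)\cap\cK(1)$. For a connected semisimple group $\bH$, a superscript $+$, as in $\bH(\A)^+$, denotes the image of the points of the simply connected cover $\widetilde\bH$.

\subsection{Parametrizing closed planes by idempotents}
\label{parameter}
Let $P$ be a closed $k$-plane, and let $U\subset V$ be the corresponding subspace of signature $(k,1)$. Let $e=e_P\in A\otimes\R$ be the orthogonal projection onto $U$, taken to be zero on the other $V_\tau$. Put
\[
\fw=e\,\fg_\R\, e=\so(U),\qquad \fc=(1-e)\,\fg_\R\,(1-e).
\]
The stabilizer of $P$ in $\bG(\R)$ is the centralizer of $e$. Its Lie algebra is $\fw\oplus\fc$, and $\fc$ is compact. Let $K_P$ be the field generated by the matrix entries of $e$. The group $\mathrm{Aut}(\C)$ acts on $A\otimes\C$, and we call the images of $e$ its \emph{conjugates}.

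\begin{lemma}\label{idem}
Distinct conjugates of $e$ have product zero. In particular $K_P$ is a number field of degree at most $m$. It is contained in the trace field of every finite-index subgroup of $\Gamma_P$.
\end{lemma}

\begin{proof}
Let $\fz\subset\fg$ be the Lie algebra of the Zariski closure of $\Gamma_P$. Then $\fz_\R\subset\fw\oplus\fc$, and $\fz_\R$ surjects onto $\fw$ by the Borel density theorem. So $\fz_\R\cap\fw$ is an ideal of the simple real Lie algebra $\fw$. It is nonzero, since otherwise $\fw$ would be a quotient of a subalgebra of $\fc$, and hence compact. Therefore
\begin{equation}\label{split}
\fz_\R=\fw\oplus\fc'\quad\text{with }\fc'\subset\fc .
\end{equation}

Let $B\subset A$ be the associative algebra generated by $\fz$. As $\dim U\geq3$, the algebra generated by $\fw$ is $\End(U)$. By \eqref{split}, $e$ is a central idempotent of $B\otimes\C$ that generates a simple ideal. The same is true of each conjugate of $e$, because $B$ is rational. Two such idempotents are equal or have product zero.

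Finally, suppose that $\sigma\in\mathrm{Aut}(\C)$ moves $e$. Then $\sigma(\fw_\C)\subset\fc_\C$, and $\Gamma_P$ acts on $\fc_\C$ through a compact group. So $\sigma$ carries the traces of $\Gamma_P$ on $\fw$ to a bounded set. These traces are unbounded on every finite-index subgroup, and so $\sigma$ moves one of them.
\end{proof}

Let $e_1=e,e_2,\dots$ be the conjugates of $e$, and let $U_j$ be the image of $e_j$ in the appropriate $V_\tau\otimes\C$. Each $U_j$ is nondegenerate of dimension $k+1$. The product $\prod_j\SO(U_j)$ is stable under $\mathrm{Aut}(\C)$, so it defines a connected semisimple $\Q$-subgroup $\bH_P\subset\bG$, with Lie algebra $\fh_P$. We record its properties.

\begin{itemize}
\item $\bH_P$ commutes with $e$, so $\bH_P(\R)$ preserves $P$. An element of $\bH_P(\Q)$ is determined by its action on $U$, since its other components are Galois conjugates of that one.
\item $\fh_P$ is the smallest rational subspace whose real span contains $\fw$. Hence $\fh_P$ is simple over $\Q$, and $P\subset Q$ implies $\bH_P\subset\bH_Q$.
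\item $\fw$ is the only noncompact simple ideal of $\fh_P\otimes\R$, so $\fh_P$ determines $P$.
\item The kernel of $\widetilde\bH_P\to\bH_P$ has exponent two, so every square in $\bH_P(\Q_\ell)$ lies in $\bH_P(\Q_\ell)^+$.
\end{itemize}

Since $\widetilde\bH_P$ is almost $\Q$-simple and noncompact at infinity, strong approximation \cite[Theorem 7.12]{PR} gives, for every $b$,
\begin{equation}\label{strong}
\bH_P(\A_f)^+\subset\bH_P(\Q)\,\cK(b)\quad\text{and}\quad\bH_P(\A_f)^+\subset\cK(b)\,\bH_P(\Q).
\end{equation}

The groups between $\bH_P$ and $\bG$ are described by the following familiar fact (compare \cite{BFMS}).

\begin{lemma}\label{inter}
Let $\bM$ be a semisimple $\Q$-group with $\bH_P\subset\bM\subset\bG$, and let $\fm$ be its Lie algebra. Then there is a closed plane $Q\supset P$ such that $\fh_Q$ is an ideal of $\fm$.
\end{lemma}

\begin{proof}
As a $\fw$-module, $\fg_\R=\fw\oplus(U\otimes U^\perp)\oplus\fc$, where $U$ is absolutely irreducible and $\fc$ is trivial. Since $\fm_\R\supset\fw$, we have
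\[
\fm_\R=\fw\oplus(U\otimes W)\oplus\fc''
\]
for subspaces $W\subset U^\perp$ and $\fc''\subset\fc$. The first two summands generate $\so(U\oplus W)$, and $\fc''$ preserves $W$. Hence $\so(U\oplus W)$ is an ideal of $\fm_\R$.

Let $Q$ be the plane of $U\oplus W$. The identity component of $\bM(\R)$ acts transitively on $Q$. It meets $\Gamma$ in a cocompact lattice, because $\bM$ is anisotropic, so $Q$ is closed. Finally $\fh_Q\otimes\C$ is the sum of the conjugates of an ideal of $\fm_\C$, and so is an ideal.
\end{proof}

\subsection{Producing intersections by rotation}
\label{rotation}
Call $\xi\in\so(V)$ an \emph{$s$-fold rotation} if its image $S$ is positive definite of dimension $2s$ and its nonzero eigenvalues are distinct. Then $S$ is an orthogonal sum of uniquely determined $\xi$-invariant two-dimensional subspaces $S_1,\dots,S_s$. We let $T_\xi=\prod_j\SO(S_j)$, acting trivially on $S^\perp$.

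A $k$-plane $P$ with subspace $U$ is \emph{oblique} to $\xi$ if
\begin{itemize}
\item the orthogonal projection of $S$ to $U$ is positive definite of dimension $2s$, and
\item $U$ contains none of the $S_j$.
\end{itemize}
Among pairs $(\xi,P)$ with $\xi$ of rank at most $2s$, it is an open condition that $\xi$ be an $s$-fold rotation and $P$ be oblique to it.

\begin{lemma}\label{oblique}
Let $P$ be a $k$-plane, and let $2\leq 2s\leq k$.
\begin{enumerate}
\item If $P$ is oblique to $\xi$, then the planes $\epsilon P$ with $\epsilon\in T_\xi$ are pairwise distinct and contain a common $(k-2s)$-plane.
\item If $U'\supsetneq U$, then $P$ is oblique to some $s$-fold rotation in $\so(U')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $U\cap S^\perp$ is the orthogonal complement in $U$ of the projection of $S$. It therefore has signature $(k-2s,1)$, and $T_\xi$ fixes it pointwise.

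The projection $S\to U$ is injective, so its adjoint $U\to S$ is surjective. Hence $(\epsilon-1)U=(\epsilon-1)S$ for $\epsilon\in T_\xi$. If $\epsilon\neq1$, this space contains some $S_j$, so it does not lie in $U$. Thus $\epsilon U\neq U$.

(2) Take an $s$-fold rotation in $\so(U)$. Conjugate it by an element $g\in\SO(U')$ that is near the identity and lies outside the proper subvarieties $\{g:gS_j\subset U\}$.
\end{proof}

\section{Number theoretic lemmas}

\subsection{On heights}
\label{heights}
The \emph{height} $\hgt(\mathfrak v)$ of a rational subspace $\mathfrak v\subset M_m(\Q)$ is the maximum norm of its primitive integral Pl\"ucker vector. For a closed plane we set $h(P)=\hgt(\fh_P)$. Since $\fh_P$ determines $P$, only finitely many closed planes have height below a given bound.

We will argue with sequences indexed by $i$, and will usually suppress the index. Given real numbers $T_i\geq2$, call a sequence of positive reals $x_i$ \emph{$T$-small} if $x_i\leq T_i^{\,c}$ for some $c$ independent of $i$. A sequence of algebraic numbers is $T$-small if the degrees are bounded and the multiplicative Weil heights are $T$-small. Matrices are $T$-small if their entries are, and subspaces are $T$-small if they have $T$-small bases.

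The standard inequalities for heights \cite[Chapter 1]{BG} give the following.
\begin{itemize}
\item[(H1)] Smallness is preserved by Galois conjugation, by a bounded number of field operations, and by taking roots of nonzero polynomials of bounded degree. Hence it is preserved by solving linear systems, and by forming eigenspaces and spectral projections.
\item[(H2)] A rational subspace is small if and only if its height is small. (The entries of an echelon basis are ratios of Pl\"ucker coordinates.)
\item[(H3)] A bounded number of small algebraic numbers have a small common denominator. Together with their conjugates they generate a field of bounded degree and small discriminant.
\end{itemize}

\begin{lemma}\label{small}
If a semisimple subalgebra $\fm\subset\fg$ has $T$-small height, then every ideal of $\fm\otimes\overline\Q$ is $T$-small. If $h(P)$ is $T$-small, then so is $e_P$.
\end{lemma}

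\begin{proof}
The commutant of $\mathrm{ad}\,\fm$ in $\End(\fm)$ is cut out by small linear equations. Its joint eigenspaces are the simple ideals of $\fm\otimes\overline\Q$, so the first claim follows from (H1). If $h(P)$ is small, then the ideal $\so(U)$ is small, and so is the associative algebra $\End(U)$ that it generates. The identity element $e_P$ of this algebra is the unique solution of a small linear system.
\end{proof}

\subsection{On split primes}
We need only weak forms of the effective Chebotarev theorem. The first statement below follows from Thorner and Zaman \cite[Theorem 3.1]{TZ}, and the second from Lagarias and Odlyzko \cite{LO}.

\begin{theorem}\label{cheb}
For each $r$ there is $c$ with the following property. Let $L/\Q$ be Galois of degree at most $r$ and discriminant $D_L$. If $x\geq(2|D_L|)^c$, then at least $\sqrt x$ primes $\ell\leq x$ split completely in $L$. Under GRH the same holds for $x\geq(2+\log|D_L|)^c$.
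\end{theorem}

\subsection{On unimodular lattices}
Let $\Lambda$ be a unimodular quadratic lattice over the integers of a finite extension of $\Q_\ell$, with $\ell$ odd. Call an idempotent $f\in\End(\Lambda)$ \emph{isotropic} if $ff^*=f^*f=0$. In that case
\[
\lambda_f(z)=1+(z-1)f+(z^{-1}-1)f^*
\]
is a one-parameter subgroup of the special orthogonal group.

\begin{lemma}\label{witt}
\begin{enumerate}
\item If $\Lambda$ has rank at least $3$, it has an isotropic idempotent of rank one.
\item If $\Lambda$ has rank at least $2s+2$, then any two isotropic idempotents of rank $s$ are conjugate by an element of $\SO(\Lambda)$ with trivial spinor norm.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the theory of non-dyadic unimodular lattices \cite[\S92]{OM}. An isotropic idempotent of rank $s$ is the same as a decomposition $\Lambda=(f\Lambda\oplus f^*\Lambda)\perp\Lambda_0$ in which the first two summands are totally isotropic of rank $s$. A unimodular lattice of rank at least $3$ splits off a hyperbolic plane, which gives (1).

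For (2), Witt cancellation gives a conjugating element $\kappa\in\mathrm O(\Lambda)$. It is a product of reflections in vectors whose norms are units, so its spinor norm is a unit. The lattice $\Lambda_0$ is unimodular of rank at least $2$, and so represents every unit. Reflections in vectors of $\Lambda_0$ commute with $f$. Composing $\kappa$ with these, we can correct first its determinant and then its spinor norm.
\end{proof}

\subsection{On adelic periods}
For a connected semisimple $\Q$-anisotropic group $\bH\subset\SL_m$, let $X_\bH$ be the image of $\bH(\A)^+$ in $\SL_m(\Q)\backslash\SL_m(\A)$. Let $\nu_\bH$ be its invariant probability measure. The following is the case of \cite[Theorem 1.1]{ELMW} in which the base field is $\Q$ and the period passes through the identity.

\begin{theorem}[Einsiedler--Lindenstrauss--Mohammadi--Wieser]\label{elmw}
There is a constant $a=a(m)\geq1$ with the following property. Let $\bH\subsetneq\bH'\subset\SL_m$ be connected, semisimple and $\Q$-anisotropic. Let $\mathcal M$ be the least height of the Lie algebra of a semisimple $\Q$-group $\bM$ with $\bH\subset\bM\subsetneq\bH'$. Let $\varphi$ be a $C^1$ function on $X_{\bH'}$ that is invariant under $\cK(b)\cap\bH'(\A_f)^+$. Then
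\[
\left|\int\varphi\,d\nu_\bH-\int\varphi\,d\nu_{\bH'}\right|\ll_m\frac{\hgt(\mathrm{Lie}\,\bH')^{a}}{\mathcal M^{1/a}}\,b\,\|\varphi\|_{C^1}.
\]
The $C^1$ norm is formed with an orthonormal basis of $\mathrm{Lie}\,\bH'(\R)$ for a fixed inner product on $M_m(\R)$.
\end{theorem}

To apply this we need a lower bound for the main term. Bounds of this kind are known in general (compare \cite[Appendix B]{EMMV}), and in our setting the proof is short.

\begin{lemma}\label{volume}
Fix a neighborhood $\Omega_1$ of the identity in $\bG(\R)$ such that $\Omega_1\times\cK(1)$ injects into $\SL_m(\Q)\backslash\SL_m(\A)$. Let $v(Q)$ be the $\nu_{\bH_Q}$-measure of the image of $(\Omega_1\times\cK(1))\cap\bH_Q(\A)^+$. If $h(Q)$ is $T$-small, then so is $1/v(Q)$.
\end{lemma}

\begin{proof}
Write $\bH=\bH_Q$ and $r=\dim\bH$, and let $\rho:\widetilde\bH\to\bH$ be the covering. Let $\omega$ be an invariant top-degree form on $\widetilde\bH$ for which $\fh_\Z=\fh_Q\cap M_m(\Z)$ has covolume one. The Tamagawa number of $\widetilde\bH$ is one \cite{Ko}, so $\nu_\bH$ is induced by the product of the local measures $|\omega|_v$. The set $\rho^{-1}(\Omega_1\times\cK(1))$ maps at most $|\ker\rho|$-to-one into $\widetilde\bH(\Q)\backslash\widetilde\bH(\A)$. Hence
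\[
v(Q)\gg|\omega|_\infty\bigl(\rho^{-1}\Omega_1\bigr)\prod_\ell|\omega|_\ell\bigl(\rho^{-1}\SL_m(\Z_\ell)\bigr).
\]
The Euclidean covolume of $\fh_\Z$ is comparable to $h(Q)$, so the first factor is $\gg1/h(Q)$.

By Lemma \ref{small} and (H3), there is a small multiple $q$ of $q_0$ that clears the denominators of $e_Q$ and is divisible by the discriminant of $K_Q$. Suppose that $\ell\nmid q$. Over an unramified extension of $\Z_\ell$, the conjugates of $e_Q$ cut out unimodular orthogonal summands of the lattices in \eqref{local}. So $\bH$ and $\widetilde\bH$ extend to semisimple group schemes over $\Z_\ell$ with Lie algebra $\fh_\Z\otimes\Z_\ell$. The factor at $\ell$ is then at least
\[
\ell^{-r}\,|\widetilde\bH(\mathbb F_\ell)|\geq(1-\ell^{-2})^r .
\]

Suppose that $\ell\mid q$. The exponential map carries $\ell^3\fh_\Z\otimes\Z_\ell$ injectively into $\bH(\Z_\ell)$ and preserves measure. Its image consists of squares, and so lies in $\bH(\Q_\ell)^+$. The factor at $\ell$ is therefore at least $\ell^{-3r}$. Altogether $v(Q)\gg h(Q)^{-1}q^{-3r}$.
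\end{proof}

\section{Arithmetic lattices I: Moving a plane within a congruence class}
\label{approx}

Let $P_1,P_2,\dots$ be distinct closed $k$-planes for $\Gamma=\bG(\Z)$, and put
\[
R_i=2+\log h(P_i).
\]
Then $R_i\to\infty$. In this section and the next, \emph{small} means $R$-small. Note that $h(P_i)$ is not small along any subsequence.

\begin{proposition}\label{move}
After passing to a subsequence, there are closed planes $P_i'\supsetneq P_i$, of constant dimension and small height, with the following property. Write $\bH'=\bH_{P'}$. Let $\Omega$ be a fixed neighborhood of the identity in $\bG(\R)$, let $b$ be a small sequence of positive integers, and let $\kappa$ be any sequence of elements of $\cK(1)\cap\bH'(\A_f)^+$. Then for all large $i$ there is $g\in\bH'(\Q)$ such that
\[
g\in\kappa\,\cK(b)\qquad\text{and}\qquad gP=\omega P\ \text{ for some }\omega\in\Omega .
\]
\end{proposition}

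\begin{proof}
Consider the integers $k'$ such that, along some subsequence, $P$ lies in a closed $k'$-plane $P'$ of small height. The integer $n$ has this property and $k$ does not. Take the least such $k'$ and pass to a corresponding subsequence. Write $\bH=\bH_P$, and let $\mathcal M$ be as in Theorem \ref{elmw}. We claim that
\begin{equation}\label{large}
\log\mathcal M_i/\log R_i\to\infty .
\end{equation}

If not, then along a further subsequence there is a semisimple $\Q$-group $\bM$ with $\bH\subset\bM\subsetneq\bH'$ whose Lie algebra $\fm$ has small height. By Lemmas \ref{inter} and \ref{small}, there is a closed plane $Q\supset P$ of small height with $\fh_Q\subset\fm\subsetneq\fh_{P'}$. In particular $Q\neq P'$. On the other hand, $\bH_Q(\R)$ preserves $P'$ and acts transitively on $Q$, and $Q$ meets $P'$. So $Q\subsetneq P'$, contradicting the choice of $k'$. This proves \eqref{large}.

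Shrink $\Omega$ so that $\Omega\times\cK(1)$ injects into $\SL_m(\Q)\backslash\SL_m(\A)$. Fix a nonnegative $C^1$ function $\psi$ with compact support in $\Omega$ that equals $1$ on a neighborhood $\Omega_1$ of the identity. Define $\varphi$ on $X_{\bH'}$ by $\varphi([x])=\psi(x_\infty)$ for
\begin{equation}\label{box}
x\in\bigl(\Omega\times\kappa\,\cK(b)\bigr)\cap\bH'(\A)^+,
\end{equation}
and by $\varphi=0$ elsewhere. This function is invariant under $\cK(b)\cap\bH'(\A_f)^+$, and its $C^1$ norm is bounded independently of $i$. Since $[\cK(1):\cK(b)]\leq b^{m^2}$, Lemma \ref{volume} gives
\[
\int\varphi\,d\nu_{\bH'}\geq v(P')\,b^{-m^2}\geq R^{-c}
\]
for some constant $c$. Both $h(P')$ and $b$ are small. So by \eqref{large} the error in Theorem \ref{elmw} decays faster than every power of $R$, and $\int\varphi\,d\nu_\bH>0$ for all large $i$.

For these $i$ there are $y\in\bH(\A)^+$, an element $x$ as in \eqref{box}, and $g_0\in\SL_m(\Q)$ with $g_0y=x$. Then $g_0=xy^{-1}$ lies in $\bH'(\Q)$. By \eqref{strong} we may write $y=\eta y'$, where $\eta\in\bH(\Q)$ and the finite part of $y'$ lies in $\cK(b)$. Put $g=g_0\eta=x(y')^{-1}$. The finite components give $g\in\kappa\,\cK(b)$. The real components give $gP=x_\infty P$, since $\bH(\R)$ preserves $P$.
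\end{proof}

\section{Arithmetic lattices II: Rational rotations and self-intersections}
\label{rational}

\begin{proposition}\label{key}
Let $P_1,P_2,\dots$ be closed $k$-planes in distinct orbits of $\Gamma=\bG(\Z)$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] all the fields $K_{P_i}$ lie in one number field, and $t=k-2$;
\item[(b)] the inequality \eqref{range} holds, and $t=0$;
\item[(c)] GRH holds, and $t=k-2$.
\end{itemize}
Then $\mu_t(P_i,\Gamma)$ is unbounded.
\end{proposition}

The proof occupies this section. Fix $J\geq1$. We will find an $i$ with $\mu_t(P_i,\Gamma)>J$.

Translating by $\Gamma$, we may assume that every $P_i$ meets a fixed compact set. Let $P_i'$ be given by Proposition \ref{move}. After passing to a subsequence, $P_i$ and $P_i'$ converge to planes $P_\infty\subsetneq P_\infty'$. We write $U,e,\bH$ for the data attached to $P$, and $U',e',\bH'$ for the data attached to $P'$.

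In cases (a) and (c), put $s=1$. In case (b), let $s$ be the number of conjugates $e_j$ of $e$ with $e'e_j=e_j$, which we may assume is independent of $i$. Their images are mutually orthogonal $(k+1)$-dimensional subspaces of $U'\otimes\C$, so $s(k+1)\leq n+1$. Thus in every case
\[
0\leq t\leq k-2s .
\]

\subsection{Choosing a torus}

\begin{lemma}\label{torus}
There are small elements $\xi\in\fh_{P'}$ and a fixed neighborhood $\Omega$ of the identity in $\bG(\R)$ such that the following holds for all large $i$. The element $e'\xi$ is an $s$-fold rotation, and $\omega P$ is oblique to it for every $\omega\in\Omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{oblique}(2), $P_\infty$ is oblique to an $s$-fold rotation $\xi_\infty\in\so(U_\infty')$. We first approximate $\xi_\infty$ by rational elements without increasing its rank.

The algebra $A$ has index at most two, so it contains an idempotent $\pi$ of rank $2s$ on $V$. For $a\in A$ and $\zeta\in\fg$, the element $a\pi\zeta\pi^*a^*$ lies in $\fg$ and has rank at most $2s$ on $V$. Over $\R$ the element $\xi_\infty$ has this form: choose $a\in\mathrm{GL}(V)$ so that $a\pi a^{-1}$ is a projection onto the image of $\xi_\infty$, and take $\zeta=a^{-1}\xi_\infty(a^*)^{-1}$. Now $A$ is dense in $\End(V)$ and $\fg$ is dense in $\so(V)$. So there are elements $\xi_0\in\fg$ whose components on $V$ have rank at most $2s$ and are arbitrarily close to $\xi_\infty$.

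Let $e_\infty'$ be the orthogonal projection onto $U_\infty'$. By the openness noted in \S\ref{rotation}, we can fix $\xi_0$ so that $e_\infty'\xi_0e_\infty'$ is an $s$-fold rotation to which $P_\infty$ is oblique. Put
\[
\xi=\sum_j e_j'\,\xi_0\,e_j',
\]
where $e_j'$ runs over the conjugates of $e'$. This sum is Galois invariant, so it lies in $\fh_{P'}$. It is small by Lemma \ref{small}. Finally, $e'\xi=e'\xi_0e'$ has rank at most $2s$ and converges to $e_\infty'\xi_0e_\infty'$. Using openness again gives the lemma.
\end{proof}

By Galois conjugation, each $e_j'\xi$ has rank $2s$ and has $2s$ distinct nonzero eigenvalues. Let $\Pi\subset A\otimes\overline\Q$ be the set of spectral projections for these eigenvalues, taken over all $j$. Its elements are small idempotents of rank one, and distinct elements have product zero. The set $\Pi$ is stable under Galois conjugation. The involution $*$ permutes it without fixed points, since it exchanges the projections for opposite eigenvalues.

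The rational points of the span of $\Pi$ form an algebra $E\subset A$. It is a product of number fields, with identity $1_E=\sum_{p\in\Pi}p$. The formula
\[
\theta(\alpha)=1-1_E+(\alpha/\alpha^*)^2
\]
defines a homomorphism of $\Q$-groups from the multiplicative group of $E$ to $\bH'$. For $\alpha\in E^\times$, the element $\theta(\alpha)$ acts on $U'$ as an element of $T_{e'\xi}$.

Choose a small multiple $q$ of $q_0$ that clears the denominators of $e'$ and of the elements of $\Pi$. An element of the maximal order $\cO_E$ is a combination of elements of $\Pi$ with algebraic integer coefficients, so $q\cO_E\subset\cO$. Let $\mathcal U$ be the group of units of $\cO_E\otimes\widehat\Z$ that are congruent to $1_E$ modulo $q$. Then
\begin{equation}\label{units}
\theta(\mathcal U)\subset\cK(1).
\end{equation}
The ray class group
\[
\mathrm{Cl}=(E\otimes\A_f)^\times/E^\times\mathcal U
\]
has order at most $q^{\dim E}$ times the class number of $\cO_E$. The discriminant of $E$ is small by (H3), so $|\mathrm{Cl}|$ is small by Minkowski's bound.

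\subsection{Good primes}
Apply Lemma \ref{small} and (H3) with $T=2h(P)$. This gives a positive integer $\Delta$ with $\log\Delta\ll R$ that clears the denominators of $e$ and is divisible by the discriminant of the Galois closure of $K_P$.

Let $L$ be the Galois closure of the field generated by $F$, by $K_{P'}$, and by the entries of the elements of $\Pi$. In cases (a) and (c) we include $K_P$ among the generators. The degree of $L$ is bounded. In cases (a) and (b) the discriminant $|D_L|$ is small, and in case (c) we have $\log|D_L|\ll R$.

Call a prime $\ell$ \emph{good} if it splits completely in $L$ and does not divide $q\Delta$. For each good prime fix an embedding $\overline\Q\to\overline\Q_\ell$. It maps $L$ into $\Q_\ell$, and we use it to regard our idempotents as elements of $A\otimes\overline\Q_\ell$.

Choose one spectral projection of $e'\xi$ from each of the $s$ pairs exchanged by $*$, and let $p$ be their sum. For good $\ell$ put
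\[
z_\ell=1_E+(\ell-1)p\in(E\otimes\Q_\ell)^\times,\qquad\text{so that}\qquad\theta(z_\ell)=\lambda_p(\ell^2).
\]
We regard local elements as adelic ones, with trivial components at the other primes.

\begin{lemma}\label{conj}
For each good prime $\ell$ there is $\kappa_\ell\in\SL_m(\Z_\ell)\cap\bH'(\Q_\ell)^+$ such that
\[
\kappa_\ell^{-1}\,\theta(z_\ell)\,\kappa_\ell\in\bH(\Q_\ell)^+ .
\]
\end{lemma}

\begin{proof}
The embedding $F\to\Q_\ell$ selects a factor $\End(\Lambda)$ in \eqref{local}, where $\Lambda$ is a unimodular $\Z_\ell$-lattice. The idempotents $e'$ and $p$ lie in this factor. So $\Lambda'=e'\Lambda$ is an orthogonal summand of $\Lambda$. It is unimodular of rank at least $k+2\geq2s+2$, and $p$ is an isotropic idempotent of rank $s$ on it.

We construct a second isotropic idempotent $f\in\End(\Lambda')$ of rank $s$, for which $\lambda_f$ takes values in $\bH$. In cases (a) and (c), $e$ is defined over $\Z_\ell$. Then $e\Lambda\subset\Lambda'$ is unimodular of rank $k+1\geq3$, and we take $f$ from Lemma \ref{witt}(1) applied to $e\Lambda$.

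In case (b), consider the $s$ conjugates $e_j$ with $e'e_j=e_j$. Since $\ell\nmid\Delta$, they are integral and defined over unramified extensions of $\Q_\ell$. The Galois group of $\Q_\ell$ permutes them, because it fixes $e'$. From each orbit choose one $e_j$, and let $\mathfrak o_j$ be the ring of integers of its field of definition. Lemma \ref{witt}(1), applied to $e_j(\Lambda\otimes\mathfrak o_j)$, gives an isotropic idempotent $f_j$ of rank one. Let $f$ be the sum of the chosen $f_j$ and all their conjugates over $\Q_\ell$. There is exactly one term for each of the $s$ mutually orthogonal $e_j$, so $f$ has the required properties.

By Lemma \ref{witt}(2), there is $\kappa_\ell\in\SO(\Lambda')$ of trivial spinor norm with $\kappa_\ell f\kappa_\ell^{-1}=p$. The group $\SO(\Lambda'\otimes\Q_\ell)$ is a direct factor of $\bH'$ over $\Q_\ell$. So $\kappa_\ell$, extended by the identity, lies in $\SL_m(\Z_\ell)\cap\bH'(\Q_\ell)^+$. Finally,
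\[
\kappa_\ell^{-1}\,\theta(z_\ell)\,\kappa_\ell=\lambda_f(\ell)^2
\]
is a square in $\bH(\Q_\ell)$, and so lies in $\bH(\Q_\ell)^+$.
\end{proof}

\subsection{Constructing the self-intersections}

\begin{proof}[Proof of Proposition \ref{key}]
The integer $q\Delta$ has $O(R)$ prime factors, and $|\mathrm{Cl}|$ is small. We apply Theorem \ref{cheb} with $x=R^c$ for a large constant $c$, using the GRH form only in case (c). It gives more than $J\,|\mathrm{Cl}|$ good primes below $R^c$. Hence there are distinct small good primes $\ell_0,\dots,\ell_J$ for which the elements $z_{\ell_j}$ have the same class in $\mathrm{Cl}$.

For $0\leq j\leq J$ we can therefore choose $\alpha_j\in E^\times$ with $\alpha_j\in\mathcal U\,z_{\ell_j}z_{\ell_0}^{-1}$. Put $\epsilon_j=\theta(\alpha_j)\in\bH'(\Q)$. By \eqref{units},
\begin{equation}\label{eps}
\epsilon_j\in\cK(1)\,\theta(z_{\ell_j})\,\theta(z_{\ell_0})^{-1}.
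\end{equation}
For $j\neq j'$, the element $\epsilon_j\epsilon_{j'}^{-1}$ lies in $\cK(1)\,\theta(z_{\ell_j})\,\theta(z_{\ell_{j'}})^{-1}$, and so is not integral at $\ell_j$. Thus the $\epsilon_j$ are distinct. An element of $\bH'(\Q)$ is determined by its action on $U'$, so they act on $U'$ as distinct elements of $T_{e'\xi}$.

Put
\[
\kappa=\kappa_{\ell_0}\cdots\kappa_{\ell_J},\qquad b=(\ell_0\cdots\ell_J)^4,\qquad y_j=\kappa^{-1}\theta(z_{\ell_j})\,\theta(z_{\ell_0})^{-1}\kappa .
\]
By Lemma \ref{conj}, $\kappa\in\cK(1)\cap\bH'(\A_f)^+$ and $y_j\in\bH(\A_f)^+$. The matrices $b^{1/2}y_j^{\pm1}$ are integral, so
\begin{equation}\label{level}
y_j\,\cK(b)\subset\cK(1)\,y_j .
\end{equation}

Since $J$ is fixed, $b$ is small. We apply Proposition \ref{move} with the neighborhood $\Omega$ of Lemma \ref{torus}. For large $i$ it gives $g\in\bH'(\Q)\cap\kappa\,\cK(b)$ such that $gP$ is oblique to $e'\xi$. Moreover $gP\subset P'$. By Lemma \ref{oblique}(1), the planes
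\[
\epsilon_0\,gP,\quad\epsilon_1\,gP,\quad\dots,\quad\epsilon_J\,gP
\]
are distinct and contain a common $(k-2s)$-plane.

It remains to check that they all lie in $\Gamma P$. By \eqref{eps} and \eqref{level},
\[
\epsilon_j\,g\in\cK(1)\,\kappa y_j\kappa^{-1}\cdot\kappa\,\cK(b)=\cK(1)\,y_j\,\cK(b)=\cK(1)\,y_j .
\]
By \eqref{strong} there is $\eta_j\in\bH(\Q)$ with $y_j\in\cK(1)\,\eta_j$. Then
\[
\gamma_j=\epsilon_j\,g\,\eta_j^{-1}\in\bG(\Q)\cap\cK(1)=\Gamma .
\]
Since $\eta_j$ preserves $P$, we have $\gamma_jP=\epsilon_j\,gP$. As $t\leq k-2s$, we conclude that $\mu_t(P,\Gamma)\geq J+1$.
\end{proof}

\section{General lattices}
\label{general}

\subsection{Triality}
We first explain why only $3$-dimensional submanifolds had to be excluded.

\begin{lemma}\label{triality}
If $\Gamma<\Isom(\HH^7)$ is a trialitarian arithmetic lattice, then every closed $k$-plane with $2\leq k<7$ has $k=3$.
\end{lemma}

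\begin{proof}
Up to finite index, $\Gamma$ consists of $F$-points of a trialitarian $F$-form of the adjoint group of $\so(7,1)$. Let $P$ be a closed $k$-plane with subspace $U$, and put $\fw=\so(U)$. The argument for \eqref{split} shows that the Zariski closure of $\Gamma_P$ has Lie algebra $\fw\oplus\fc'$ with $\fc'\subset\so(U^\perp)$. This Lie algebra is defined over $F$.

Suppose that $k\neq3$, so that $\fw_\C$ is a simple ideal. Each conjugate of $\fw_\C$ over $F$ then either equals $\fw_\C$ or lies in $\fc'_\C$. In both cases it annihilates a nonzero vector of the standard representation. Since the form is trialitarian, some element of $\mathrm{Aut}(\C/F)$ carries a half-spin representation to the standard one. Hence $\fw$ annihilates a nonzero vector of a half-spin representation. But $\fw$ contains the generator of a plane rotation, which acts there with eigenvalues $\pm\sqrt{-1}/2$. This is a contradiction.
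\end{proof}

\subsection{Reduction to the classical case}
Bader, Fisher, Miller and Stover \cite[Theorem 1.1]{BFMS} proved that a lattice in $\SO_0(n,1)$ is arithmetic if its quotient contains infinitely many maximal totally geodesic submanifolds of dimension at least two. Here maximal means maximal among the proper ones.

\begin{proof}[Proof of Theorems \ref{main}, \ref{main2} and \ref{main3}]
Let $t=k-2$ for Theorems \ref{main} and \ref{main3}, and let $t=0$ for Theorem \ref{main2}. When $k=3$, the inequality \eqref{range} forces $n\leq6$, so no exceptional submanifolds arise in Theorem \ref{main2}.

Suppose that one of the theorems fails. Then some cocompact lattice $\Gamma<\Isom(\HH^n)$ has infinitely many inequivalent non-exceptional closed $k$-planes $P_i$ that satisfy the hypothesis of that theorem and have $\mu_t(P_i,\Gamma)$ bounded. Choose such an example with $n$ least.

Trace fields can only shrink on passing to subgroups, and \eqref{range} persists when $n$ decreases. By Lemma \ref{mult}(1) we may assume that $\Gamma$ is torsion-free and preserves orientation. By Lemma \ref{mult}(2) and the choice of $n$, each proper closed plane contains translates of only finitely many $P_i$. Every $P_i$ lies in a maximal proper closed plane, so there are infinitely many orbits of these. Hence $\Gamma$ is arithmetic.

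If $n=3$, then $k=2$, and an arithmetic Kleinian group with a cocompact Fuchsian subgroup is defined by a quadratic form \cite[\S10.2]{MR}. If $n=7$, then $\Gamma$ is not trialitarian, by Lemma \ref{triality} and the assumption that the $P_i$ are not exceptional. In all cases $\Gamma$ is therefore classical.

By Lemma \ref{mult}(1), the numbers $\mu_t(P_i,\bG(\Z))$ are bounded. After passing to a subsequence, the $P_i$ lie in distinct $\bG(\Z)$-orbits. In the setting of Theorem \ref{main}, Lemma \ref{idem} shows that $K_{P_i}\subset K$ for all $i$. Thus case (a), (b) or (c) of Proposition \ref{key} applies, and gives a contradiction.
\end{proof}

\end{document}
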